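\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\head}[1]{\par\medskip\noindent\underline{\bf #1}\par\smallskip\noindent}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf A Droplet within the Heisenberg Model.}

\begin{quote}\small
{\bf Abstract.} Droplets of the spherical lattice gas are diffusive and have a
cosine profile. We extend this result to the nearest-neighbour $O(N)$ models,
$N\ge3$, in dimensions $d\ge3$. Under a constraint on the total magnetization
their droplets are always diffusive. Below the critical temperature of the
spherical gas they differ from its cosine profiles by an explicit error, which
vanishes both as $N\to\infty$ and as $\beta\to\infty$. For the classical
Heisenberg model at a fixed low temperature we find the shape exactly: it is a
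conical spiral along one lattice axis, with no higher harmonics. We also find the
mixed phase and the generalized quasi-averages.

{\sc key words:} Droplet shape; Heisenberg model; large deviations; quasi-averages.
\end{quote}

\section{Introduction.}

A system which is denied its equilibrium value of the order parameter must
become inhomogeneous. A discrete system does so by putting up a wall between two
phases. A system with continuous symmetry has a cheaper option, since it can turn
its order parameter slowly across the whole volume. The saving is paid for by
whoever attempts a proof. In a cube of side $n$ the shape is decided by free
energies of order $n^{d-2}$, so even errors of surface order are too large.

The discrete case has been understood since the work of Minlos and Sinai and
the subsequent Wulff construction, see \cite{dks}. On the continuous side,
Patrick \cite{pat} solved the spherical lattice gas. He showed that its
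droplets are diffusive, found their cosine profiles, and localized them by
generalized quasi-averages. He concluded with the hope that the $O(N)$ models
behave in a similar way.

Later, Lukkarinen \cite{luk} treated condensation into several modes for general
spherical models. The approach of the $O(N)$ model to the spherical one as
$N\to\infty$ was studied in \cite{ak}, and uniformly in the volume in
\cite{jhl}. Those two papers deal with local observables of the unconstrained
model. Physicists have long expected spin waves to dominate the
constrained model. They appear as saddle points in \cite{rw}, in large-$N$
calculations \cite{ms,rdsb}, and in simulations \cite{ekm}. The spiral itself is
therefore not new, but we know of no proof that it is the droplet shape for a
finite $N\ge3$ at a positive temperature.

We prove this for the Heisenberg model, $N=3$, at sufficiently low temperatures.
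Reflection positivity reduces the problem to profiles depending on one
coordinate. The Lee--Yang theorem shows that the unknown cost of such profiles
is smooth and close to the Dirichlet integral. Symmetry then forces the minimizer
to be an exact spiral. For every $N\ge3$ we also obtain the spherical profile with
an explicit error.

Section 2 defines the model and collects known facts, and Section 3 states the
results. Section 4 treats general $N$. Section 5 contains an auxiliary result on
pure phases. The exact shape is derived in Section 6, the mixed phase and the
quasi-averages in Section 7. Section 8 is a discussion.

\section{The model and useful facts.}

\head{The Gibbs distribution.}
Let $d\ge3$, $N\ge3$ and $V_n=(\mathbb Z/n\mathbb Z)^d$. The spins $S_x$,
$x\in V_n$, are unit vectors in $\mathbb R^N$, whose standard basis is
$e_1,\dots,e_N$. We write $S=(S^1,S^\perp)$. The dot product is bilinear,
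also for complex vectors. Put
\[
Z_n(h)=\int\exp\Big(\beta\sum_{\langle xy\rangle}S_x\cdot S_y
+\sum_xh_x\cdot S_x\Big)\prod_xdS_x .
\]
Let $P_n$ be the Gibbs distribution with $h=0$, and $E_n$ its expectation.
As is usual for the Wulff construction, we impose the constraint as an inequality:
\[
P_n^\rho=P_n\big(\,\cdot\mid |M_n|\le\rho\big),\qquad
M_n=n^{-d}\sum_xS_x,\qquad 0<\rho<1 .
\]
The spontaneous magnetization $m_*$ is the maximum of $|\nu(S_0)|$ over
translation-invariant Gibbs states $\nu$ on $\mathbb Z^d$.

For $k\in(-n/2,n/2]^d$ let $\hat S_k=n^{-d}\sum_xS_xe^{-2\pi ik\cdot x/n}$.
Set $\lambda(\vartheta)=2\sum_j(1-\cos\vartheta_j)$ and
$\lambda_k=\lambda(2\pi k/n)\ge16|k|^2/n^2$. Finally,
\[
g=\int_{[-\pi,\pi]^d}\frac{d\vartheta}{(2\pi)^d\lambda(\vartheta)},\qquad
\gamma=g/\beta,\qquad s^2=1-N\gamma .
\]

\head{Gaussian domination.}
Attach compactly supported finite measures $\pi_y$ on a Euclidean space to the
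sites of $(\mathbb Z/n\mathbb Z)^D$, and vectors $a_b$ to its bonds. The
argument of Fr\"ohlich, Simon and Spencer \cite{fss} gives
\begin{equation}\label{fss}
Z(\{\pi_y\},a):=\int e^{-\frac\beta2\sum_b|\nabla_b\phi-a_b|^2}
\prod_y\pi_y(d\phi_y)\le\prod_yZ(\pi_y,0)^{1/n^D},
\end{equation}
where $Z(\pi_y,0)$ has the same measure $\pi_y$ at every site. Indeed, for $D=1$
the left side is the trace of a product of $n$ positive operators separated by
unitary shifts, and (\ref{fss}) is H\"older's inequality for traces. For $D>1$
one applies this in each direction in turn. In particular,
\begin{equation}\label{gd}
E_n\exp\Big(\sum_ba_b\cdot\nabla_bS\Big)\le\exp\Big(\frac1{2\beta}\sum_b|a_b|^2\Big),
\qquad n^dE_n|\hat S^\alpha_k|^2\le\frac1{\beta\lambda_k}\quad(k\ne0).
\end{equation}
Both bounds also hold in a constant external field.

\head{The Lee--Yang theorem.}
We use it in the following form, see \cite[Theorem 1.1]{liu} or
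\cite[Corollary 1]{sun}:
\begin{equation}\label{ly}
Z_n(h)\ne0\quad\text{if}\quad
\operatorname{Re}h^1_x>|\operatorname{Im}h_x^\perp|\ \text{ for all }x .
\end{equation}
The Lee--Yang property for $N=3$ goes back to \cite{dn}.

\head{Plane rotators.}
Let $A$ and $B$ be integer combinations of the angles $\theta_x$ of a
ferromagnetic XY model whose boundary angles are $0$. The variables
$\cos A(\theta)$ have nonnegative means and covariances \cite{gin}. Let $\theta'$
be an independent ferromagnetic system with arbitrary boundary angles and no
larger couplings. Then for all real $\alpha,\mu$, see \cite{mmp},
\begin{equation}\label{mmp}
\big\langle\big(\cos A(\theta)-\cos(A(\theta')-\alpha)\big)\,
e^{\mu\cos B(\theta)\cos B(\theta')}\big\rangle\ge0 .
\end{equation}
Indeed, with $\theta=\phi-\chi$ and $\theta'=\phi+\chi$ the integrand expands into
products $F(\phi)F(\chi)$ with nonnegative coefficients.

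\head{The entropy criterion.}
Suppose that a translation-invariant measure has relative entropy $o(n^d)$ with
respect to the Gibbs distribution in a cube of side $n$. Then it is a Gibbs state
\cite[Chapter 15]{geo}. The same holds for local limits of translation-invariant
measures on tori. Only the Markov property is needed. Place $cn^d$ separated copies
of a box in the cube. By the chain rule and convexity, each contributes at least the
conditional relative entropy of the box given a fixed annulus around it, so this
entropy vanishes. The criterion therefore also applies to the joint spin--bond
measures of Section 5.

\section{Macro profiles and the main results.}

The {\em profile\/} of a configuration is the function $m_n(\xi)=S_{[n\xi]}$ on
$\T^d=(\mathbb R/\mathbb Z)^d$. It belongs to
$X=\{m\in L^2(\T^d;\mathbb R^N):|m|\le1\}$, which is compact and metrizable in the
weak topology. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$
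product and norm, $\hat m_k$ for the Fourier coefficients, and $\bar m=\hat m_0$.
The {\em block profile\/} $\tilde m_n$ is built in the same way from the averages
$\tilde S_x$ of the spins over $x+[0,\ell)^d$. A {\em droplet\/} is a point in the
support of a subsequential limit law of $m_n$ under $P^\rho_n$.

The results are as follows. The third is the main one.

\begin{enumerate}
\item {\em Droplets are diffusive.} For all $N\ge3$ and $\beta>0$, every droplet
belongs to the Sobolev space $H^1$, and $\|\nabla m\|^2\le4\pi^2(1+2\gamma)$.
In particular it has no jump across any hypersurface.

\item {\em They are close to the spherical ones.} Let $\rho^2<s^2$ and
$\eta=5\gamma/s^2$. Every droplet has the form
\[
m(\xi)=\bar m+\sqrt2\sum_{j=1}^d
\big(\mathbf a_j\cos2\pi\xi_j+\mathbf b_j\sin2\pi\xi_j\big)+w(\xi),
\]
where $w$ contains only the modes $|k|>1$, and
\[
0\le\rho^2-|\bar m|^2\le\eta,\quad
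\Big|\sum_j(|\mathbf a_j|^2+|\mathbf b_j|^2)-(s^2-\rho^2)\Big|\le\eta,\quad
\|\nabla w\|^2\le8\pi^2\eta .
\]

\item {\em The exact shape.} Let $N=3$. There is $\beta_0(\rho,d)<\infty$ such
that the following holds for each fixed $\beta\ge\beta_0$. Let $\mathcal S$ be the
set of conical spirals
\[
m(\xi)=O\Big(\rho,\ \sqrt{m_*^2-\rho^2}\,\cos2\pi\xi_j,\
\sqrt{m_*^2-\rho^2}\,\sin2\pi\xi_j\Big),\qquad O\in O(3),\ 1\le j\le d .
\]
If $\ell=\ell_n\to\infty$, $\ell_n/n\to0$ and $\delta>0$, then for some $c>0$ and
all large $n$
\[
P_n^\rho\big(\operatorname{dist}_{L^2}(\tilde m_n,\mathcal S)>\delta\big)
\le e^{-cn^{d-2}} .
\]

\item {\em The mixed phase.} Under the assumptions of item 3, $m_n$ converges in
law to the spiral with independent uniform $O$ and $j$. In this limit
\[
E\,m(\xi)\cdot m(\xi')=\rho^2+(m_*^2-\rho^2)\,\frac1d\sum_{j=1}^d\cos2\pi(\xi_j-\xi_j').
\]

\item {\em Quasi-averages.} Under the same assumptions, tilt $P_n^\rho$ by
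$\exp(\epsilon_nn^d\langle f,m_n\rangle)$, where $f\in L^2$ and
$n^{-d}\ll\epsilon_n\ll n^{-2}$. Then $m_n$ concentrates on the maximizers of
$\langle f,\cdot\rangle$ in $\mathcal S$. Thus a field of any shape selects
droplets without deforming them.
\end{enumerate}

To compare with \cite{pat}, put $\beta=NJ\beta'$, where $J$ and $\beta'$ are the
coupling and the inverse temperature used there. The critical value found there is
$\beta_c(\rho)=g/(J(1-\rho^2))$, so
\[
s^2-\rho^2=(1-\rho^2)\big(1-\beta_c(\rho)/\beta'\big).
\]
This is the squared amplitude of the spherical droplet. Since $\eta\le5/(Ns^2)$,
item 2 recovers it as $N\to\infty$ for every $\beta'>\beta_c(\rho)$, with the
thermodynamic limit taken first.

\section{Diffusive droplets.}

Since $X$ is compact, every sequence of sizes has a subsequence along which
$m_n$ obeys a large deviation principle under $P_n$ with speed $n^{d-2}$
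\cite[Lemma 4.1.23]{dz}. We work along such a subsequence; no constant in our bounds
on its rate function $I$ depends on the choice. The function $I$ is lower
semicontinuous. It is invariant under $O(N)$, translations and permutations of the
axes. The large deviation bounds show that, outside any neighbourhood of
\begin{equation}\label{D}
\mathcal D=\{m:|\bar m|\le\rho,\ I(m)\le I_\rho\},\qquad
I_\rho=\inf_{|\bar m|<\rho}I(m),
\end{equation}
the measure $P_n^\rho$ has mass at most $e^{-cn^{d-2}}$. We shall see that
$I_\rho<\infty$. By Varadhan's lemma,
\[
\Phi(h):=\lim n^{2-d}\ln E_ne^{n^{d-2}\langle h,m_n\rangle}
=\max_m\big(\langle h,m\rangle-I(m)\big).
\]
Both $\Phi$ and its finite-$n$ versions are $1$-Lipschitz in $L^1$.

\begin{lemma}\label{low}
We have $I(m)\ge\frac\beta2\|\nabla m\|^2$. Write $\xi=(t,y)\in\T\times\T^{d-1}$.
For bounded $h$ and smooth $a=(a_2,\dots,a_d)$,
\begin{equation}\label{slice}
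\Phi(h-\operatorname{div}_ya)\le\frac{\|a\|^2}{2\beta}+\int\Phi(h_y)\,dy,
\end{equation}
where $h_y=h(\cdot,y)$ is regarded as a field on $\T^d$ depending only on $t$.
\end{lemma}

\begin{proof}
On the bond leaving $x$ in direction $j$ put $a_b=n^{-1}a_j(x/n)$. Then
$\sum_ba_b\cdot\nabla_bS=-n^{d-2}(\langle\operatorname{div}a,m_n\rangle+o(1))$.
So (\ref{gd}) gives
$I(m)\ge-\langle\operatorname{div}a,m\rangle-\|a\|^2/2\beta$ for all smooth
$a=(a_1,\dots,a_d)$, which is the first claim. For the second, use (\ref{fss}) with
$D=d-1$ and shifts $a_b/\beta$. The sites are the lines parallel to the first axis,
and $\pi_y$ includes the couplings and fields within a line. This proves
(\ref{slice}) for continuous $h$, and the Lipschitz property extends it.
\end{proof}

For an even continuous periodic function $0\le\varphi\le1$ put
$\varphi_k=\varphi(2\pi k/n)$ and
$\gamma_\varphi=\beta^{-1}(2\pi)^{-d}\int\varphi/\lambda$.

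\begin{lemma}\label{high}
For fixed $L,\delta>0$,
\begin{equation}\label{hi}
P_n\Big(\sum_{|k|>L}\varphi_k|\hat S_k|^2>N\gamma_\varphi+\delta\Big)
\le e^{-(4\beta L^2\delta-o(1))n^{d-2}} .
\end{equation}
Let $I(m)<\infty$, and let $A_n$ be events with $P_n(A_n^c)\le e^{-cn^d}$. Then there
are configurations in $A_n$ with $m_n\to m$ and
$\limsup\sum_k\varphi_k|\hat S_k|^2\le\|m\|^2+N\gamma_\varphi+\delta$.
In particular, $\|m\|^2\ge s^2$.
\end{lemma}

\begin{proof}
Call the sum in (\ref{hi}) $Y$. Put $\mu=8\beta L^2/n^2$ and
$x_k=\mu\varphi_k/(\beta\lambda_k)\le L^2/(2|k|^2)$. Linearize the square by a
Gaussian integral and apply (\ref{gd}). This gives
\[
\ln E_ne^{\mu n^dY/2}\le-\frac N2\sum_{|k|>L}\ln(1-x_k)
\le\frac N2\sum_{|k|>L}(x_k+x_k^2)=\frac{\mu n^d}2\big(N\gamma_\varphi+o(1)\big),
\]
because $\sum_{k\ne0}|k|^{-4}=o(n^{d-2})$. Chebyshev's inequality yields (\ref{hi}).

Choose $L$ with $4\beta L^2\delta>I(m)$. For large $n$, any fixed neighbourhood of
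$m$ is more probable than the union of $A_n^c$ and the event in (\ref{hi}). The
finitely many modes $|k|\le L$ are weakly continuous, and the second claim follows.
For the last one take $\varphi=1$ and use $\sum_k|\hat S_k|^2=1$.
\end{proof}

\begin{lemma}\label{trial}
There is $m_0\in[0,1]$ such that, for all $R\in H^1(\T;SO(N))$ and $v=Re_1$,
\begin{equation}\label{up}
I(m_0v)\le\frac\beta2m_0^2\|v'\|^2+\frac g2\sum_{\alpha=1}^N\|R'e_\alpha\|^2 .
\end{equation}
If $s^2>0$, then $s^2\le m_0^2\le s^2+3\gamma/s^2$.
\end{lemma}

\begin{proof}
Take $K>0$ at which the convex function $\Phi(Ke_1)$ has a derivative $m_K$. Let
$Q_n$ be the Gibbs distribution in the field $Kn^{-2}e_1$. Then $M^1_n\to m_K$ in
$Q_n$-probability. Integration by parts with respect to a global rotation gives
$Kn^{d-2}Q_n((M_n^\alpha)^2)=Q_n(M^1_n)$ for $\alpha\ge2$. Together with
(\ref{gd}), this shows that $m_n\to m_Ke_1$ in probability.

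Along a further subsequence, let $\sigma_1$ and $\sigma_2$ be the limits of
$Q_n((S_0^1)^2)$ and $Q_n((S_0^2)^2)$. By (\ref{gd}),
\[
m_K^2\le\sigma_1\le m_K^2+\gamma,\qquad\sigma_2\le\gamma,\qquad
\sigma_1+(N-1)\sigma_2=1 .
\]
Hence $m_K^2\ge s^2$. Mermin's inequality \cite{mer} reads
\[
n^dQ_n(|\hat S^2_k|^2)\ge
\frac{Q_n(M_n^1)^2}{\beta\lambda_kQ_n(S_x^1S_y^1+S_x^2S_y^2)+Kn^{-2}Q_n(M_n^1)},
\]
where $x,y$ are neighbours. If $s^2>0$, summation over $k$ gives
$\sigma_2\ge\gamma m_K^2/(m_K^2+2\gamma)\ge\gamma-2\gamma^2/s^2$. Therefore
$m_K^2\le1-(N-1)\sigma_2\le s^2+3\gamma/s^2$.

Put $R_x=R(x_1/n)$, and let $Q_n^R$ be the law of $(R_xS_x)$ under $Q_n$. Its profile
tends to $m_Kv$. By symmetry $Q_n(S_x^\alpha S_y^{\alpha'})=0$ for
$\alpha\ne\alpha'$, so the relative entropy is
\[
H(Q_n^R|P_n)=H(Q_n|P_n)+\frac\beta2\sum_{\langle xy\rangle}\sum_\alpha
Q_n(S_x^\alpha S_y^\alpha)\,|(R_x-R_y)e_\alpha|^2 .
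\]
The first term is at most $Kn^{d-2}$. Also
$\sum_{\langle xy\rangle}|(R_x-R_y)e_\alpha|^2\le n^{d-2}\|R'e_\alpha\|^2$.
The entropy inequality now gives (\ref{up}) with $m_K$ in place of $m_0$ and an
extra term $K$. Let $K\downarrow0$ in such a way that $m_K$ converges, and use lower
semicontinuity.
\end{proof}

Let $T(t)$ be the rotation through the angle $2\pi t$ in the plane $(e_2,e_3)$.
Let $R_r$ be the rotation in the plane $(e_1,e_2)$ which takes $e_1$ to
$re_1+\sqrt{1-r^2}\,e_2$. For the spiral $v_r(t)=T(t)R_re_1$, Eq.~(\ref{up}) gives
\[
I(m_0v_r)\le2\pi^2\beta\big(m_0^2(1-r^2)+2\gamma\big).
\]
Taking $r=0$ and using Lemma \ref{low}, we obtain item 1.

If $\rho^2<s^2$, we let $r\uparrow\rho/m_0$ and find
$I_\rho\le2\pi^2\beta(s^2-\rho^2+\eta)$. For $m\in\mathcal D$, Lemma \ref{low} then
gives
\[
(\|m\|^2-s^2)+(\rho^2-|\bar m|^2)+\sum_{|k|>1}(|k|^2-1)|\hat m_k|^2\le\eta .
\]
All three terms are nonnegative, the first by Lemma \ref{high}. Since $|k|^2\ge2$ in
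the last sum, item 2 follows from Parseval's identity.

\section{Pure phases of the Heisenberg model.}

From now on $N=3$. A droplet could lower its cost by using a phase with a smaller
magnetization. Here we show that no such phase exists. We include a full proof,
since we know of no published one.

\begin{lemma}\label{pure}
Every ergodic Gibbs state $\nu$ has $|\nu(S_0)|=m_*$. If $I(m)<\infty$, then
$|m|=m_*$ almost everywhere.
\end{lemma}

\head{Step 1. Transverse clusters are finite.}
Fix a unit vector $e$. Given the spins, open each bond $xy$ independently with
probability $1-\exp(-2\beta[(e\cdot S_x)(e\cdot S_y)]_+)$, see \cite{wol}. The sign of
$e\cdot S$ is constant on each of the resulting {\em $e$-clusters}. Reversing it on a
cluster does not change the joint weight. We claim that if $\nu$ is ergodic and
$e\cdot\nu(S_0)=0$, then all $e$-clusters are finite.

Following an idea of Sheffield \cite{she}, reverse all infinite negative clusters.
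Inside a cube this reverses the clusters meeting some subset of its boundary. There
are $e^{O(n^{d-1})}$ subsets, and each such reversal preserves the joint distribution
with free boundary conditions. The new law thus has density at most $e^{O(n^{d-1})}$
with respect to that distribution. By the entropy criterion it is a joint Gibbs
state.

Its infinite clusters are all positive, and its finite clusters can be reversed.
Hence each bond is open with positive conditional probability given the other
bonds. By the Burton--Keane theorem, in the form \cite{gkn}, there is at most one
infinite cluster. The bonds were not changed, so the same is true for $\nu$. If that
cluster existed, its sign would be deterministic by ergodicity. Finite clusters
contribute nothing to $e\cdot\nu(S_0)$, which would then be nonzero. This proves the
claim.

\head{Step 2. Comparison with the plus state.}
Write $S=(p\cos\theta,p\sin\theta,\pm q)$, where $p,q\ge0$ and $p^2+q^2=1$. Given
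$p$, the angles form an XY model with couplings $\beta p_xp_y$. The signs form an
Ising model with couplings $\beta q_xq_y$.

Let $\mu_\Lambda$ be the Gibbs distribution in a box $\Lambda$ with all outer spins
equal to $e_1$. The density of $p$ under $\mu_\Lambda$, relative to a product measure,
is proportional to the product $Z^{XY}_+Z^{\rm Is}_{\rm free}$ of the two partition
functions. By the inequalities of Ginibre and Griffiths, the mixed second
derivatives of its logarithm are nonnegative. So $p$ satisfies the FKG inequality,
as observed in \cite{cc}.

Let $\nu$ be any Gibbs state with finite $e_3$-clusters. Condition on $p$ and
$\theta$ outside $\Lambda$, and on the bonds with both ends outside $\Lambda$. The
outer clusters adjacent to $\Lambda$ are finite, so their signs are summed freely.
The conditional density of $p$ in $\Lambda$ is therefore proportional to
$Z^{XY}Z^{\rm Is}$, where $Z^{\rm Is}$ belongs to a zero-field ferromagnet with one
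extra spin for each of these clusters.

Differentiate the logarithms in $p_x$. By (\ref{mmp}), $Z^{XY}/Z_+^{XY}$ decreases in
$p$. By Griffiths' inequality, $Z^{\rm Is}/Z_{\rm free}^{\rm Is}$ increases in $q$, so
it also decreases in $p$. By FKG, the field $p$ is stochastically smaller under $\nu$
than under $\mu_\Lambda$.

Next, $\cos^i\theta$ is a positive combination of cosines of multiples of $\theta$.
By (\ref{mmp}), the conditional mean of $(S_0^1)^i$ given $p$ is at most its value under
$\mu_\Lambda$, and the latter increases in $p$. Hence
$\nu((S_0^1)^i)\le\mu_\Lambda((S_0^1)^i)$.

Let $\mu^+$ be a limit point of $|\Lambda|^{-1}\sum_{x\in\Lambda}\mu_{\Lambda-x}$
along growing cubes. It is a translation-invariant Gibbs state, its field $p$
dominates that of $\nu$, and
\begin{equation}\label{mom}
\nu\big((S_0^1)^i\big)\le\mu^+\big((S_0^1)^i\big),\qquad i=1,2,\dots
\end{equation}
An ergodic state can be rotated about $e_1$ so that Step 1 applies with $e=e_3$. Thus
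(\ref{mom}) holds for all translation-invariant Gibbs states too.

It follows that $\mu^+(S_0^1)=m_*$, and that almost all ergodic components of $\mu^+$
have mean $m_*e_1$. So $\mu^+$ has finite $e_2$- and $e_3$-clusters. Let $\mathcal T$ be
the tail $\sigma$-field. Then (\ref{mom}) applies to $\mu^+(\cdot|\mathcal T)$, and
averaging shows that it holds with equality. In particular,
$\mu^+(e^{zS_0^1}|\mathcal T)$ is almost surely constant.

\head{Step 3. A dilute random field.}
Let $\Pi_x$ be Poisson variables with mean $\tau$, and let $G_x$ be standard Gaussian
vectors in the plane $(e_2,e_3)$, all independent. Write $\mathbb E$ for the average
over them, and put
\[
h_x=z\Pi_xe_1+\sqrt{\tau/3}\,G_x,\qquad
\psi_{n,\tau}(z)=\frac1{\tau n^d}\,\mathbb E\ln\frac{Z_n(h)}{Z_n(0)} .
\]
By (\ref{ly}) and Hurwitz's theorem, $Z_n(h)\ne0$ for $\operatorname{Re}z>0$. For
real $z$, differentiation of the Poisson and Gaussian laws gives
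\begin{equation}\label{der}
\partial_\tau(\tau\psi_{n,\tau})=\mathbb E\Big[\ln\langle e^{zS_0^1}\rangle_h
+\tfrac16\big(\langle|S_0^\perp|^2\rangle_h-|\langle S_0^\perp\rangle_h|^2\big)\Big].
\end{equation}
Hence $|\psi_{n,\tau}(z)|\le z+1/6$ for $z>0$. Also
$\operatorname{Re}\psi_{n,\tau}(z)\le\psi_{n,\tau}(\operatorname{Re}z)$. By the
Borel--Carath\'eodory inequality, the $\psi_{n,\tau}$ are holomorphic and form a
normal family in the right half-plane. Let $\psi$ be a subsequential limit, as first
$n\to\infty$ and then $\tau\to0$.

By Jensen's inequality, (\ref{der}) is at most $\Psi(\mathbb E\langle\cdot\rangle_h,z)$,
where
\[
\Psi(\nu,z)=\ln\nu(e^{zS_0^1})+\tfrac16\big(1-\nu((S_0^1)^2)\big).
\]
As $n\to\infty$ and $\tau\to0$, every limit point $\nu$ of
$\mathbb E\langle\cdot\rangle_h$ is a translation-invariant zero-field Gibbs state.
Expanding the exponential and using (\ref{mom}), we get
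\[
\Psi(\mu^+,z)-\Psi(\nu,z)\ge\big(\tfrac12z^2e^{-z}-\tfrac16\big)
\big[\mu^+((S_0^1)^2)-\nu((S_0^1)^2)\big]\ge0,\qquad1\le z\le2 .
\]
Thus $\psi(z)\le\Psi(\mu^+,z)$ on $[1,2]$.

Conversely, for every translation-invariant Gibbs state $\nu$ and every $z>0$,
\begin{equation}\label{lb}
\psi(z)\ge\nu\Big[\ln\nu(e^{zS^1_0}|\mathcal T)
+\tfrac16\big(|S_0^\perp|^2-|\nu(S_0^\perp|\mathcal T)|^2\big)\Big].
\end{equation}
To see this, replace $P_n$ by $\nu$, which changes the logarithm by $O(n^{d-1})$. Tile
the volume by cubes of side $l$, separated by corridors of width one. Condition on the
corridor spins and apply Jensen's inequality to them. The cubes decouple, and the
corridors contribute $O(z/l)$ to $\psi$. As $\tau\to0$, each site of a cube contributes
the bracket in (\ref{der}), evaluated in the zero-field conditional distribution of the
cube. As $l\to\infty$, backward martingale convergence gives (\ref{lb}).

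If the $e_2$- and $e_3$-clusters of $\nu$ are finite, then $\nu(S_0^\perp|\mathcal T)=0$.
For $\nu=\mu^+$, Eq.~(\ref{lb}) therefore says that $\psi\ge\Psi(\mu^+,\cdot)$. So
$\psi=\Psi(\mu^+,\cdot)$ on $[1,2]$, and by analyticity on $(0,\infty)$. Now let $\nu$ be
ergodic with $\nu(S_0^\perp)=0$. Letting $z\downarrow0$ in (\ref{lb}), we obtain
\begin{equation}\label{rev}
\nu(|S_0^\perp|^2)\le\mu^+(|S_0^\perp|^2).
\end{equation}

\head{Step 4. The case of equality.}
For this $\nu$, Step 2 gives $\nu((S_0^\alpha)^2)\ge\mu^+((S_0^\alpha)^2)$ for
$\alpha=3$, and by symmetry for $\alpha=2$. By (\ref{rev}) both are equalities. The two
laws of the field $p$ are ordered and give each $p_x^2$ the same mean, so they coincide.

In both states the clusters are finite. Given $p$, the signs therefore have the
two-point function of the free Ising state. To see this, condition on the clusters
leaving a large box. The remaining region carries free boundary conditions, and it
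exhausts the lattice as the box grows.

Let $\langle\cdot\rangle_p^+$ be the infinite-volume XY plus state with couplings
$\beta p_xp_y$. By (\ref{mmp}), in both states
\begin{equation}\label{xy}
E\big(\cos(\theta_x-\theta_y)\mid p\big)\le\langle\cos(\theta_x-\theta_y)\rangle^+_p .
\end{equation}
For $\mu^+$ equality holds. Indeed,
$F(p)=p_xp_y\langle\cos(\theta_x-\theta_y)\rangle_p^+$ is increasing, so
$\mu_\Lambda(p_xp_y\cos(\theta_x-\theta_y))\ge\mu_\Lambda(F)\ge\mu^+(F)$ whenever
$x,y\in\Lambda$.

Integration by parts on the sphere, applied to the function $(S_0^3)^2/2$, gives in any
Gibbs state
\[
\beta\sum_{y\sim0}E\big[q_0^2p_0p_y\cos(\theta_0-\theta_y)\big]
=E\Big[1-3q_0^2+\beta p_0^2\sum_{y\sim0}S_0^3S_y^3\Big].
\]
The right side is the same for $\nu$ and $\mu^+$. Hence (\ref{xy}) is an equality for
$\nu$ when $x,y$ are neighbours.

We propagate this equality as in \cite{mmp}. Fix $p$. Suppose that $\cos A$ and $\cos B$
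have equal means in the two XY states, where $A=\theta_x-\theta_y$ and
$B=\theta_0-\theta_x$. The left side of (\ref{mmp}), with $\alpha=0$, then vanishes at
$\mu=0$, and so does its derivative in $\mu$. Since $\langle\cos B\rangle_p^+>0$, the
means of $2\cos A\cos B=\cos(A+B)+\cos(A-B)$ agree. By (\ref{mmp}) they agree term by
term. Induction along a path gives equality in (\ref{xy}) for all pairs.

Thus $S_0^1S_x^1+S_0^2S_x^2$ has the same mean under $\nu$ and $\mu^+$. Averaging over
$x$ yields $|\nu(S_0)|=m_*$.

\head{Step 5. Profiles.}
For a translation-invariant Gibbs state, $\nu(|\tilde S_0|)\ge m_*$, and
$\nu(|\tilde S_0|^2)$ decreases to $m_*^2$ along $\ell=2^i$. By Dini's theorem,
$\sup_\nu\nu((|\tilde S_0|-m_*)^2)<\delta^2$ for all large $\ell$ of this form. Hence the
event
\[
A_n=\Big\{n^{-d}\sum_x(|\tilde S_x|-m_*)^2\le\delta^2\Big\}
\]
satisfies $P_n(A_n^c)\le e^{-cn^d}$. Otherwise the measures $P_n(\cdot|A_n^c)$ would
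contradict the entropy criterion.

Let $I(m)<\infty$. Apply Lemma \ref{high}, taking for $\varphi$ the squared modulus of
the Fourier multiplier of block averaging. The configurations it provides also satisfy
$\tilde m_n\to m$ weakly. By convexity, $\|(|m|-m_*)_+\|\le\delta$. By Parseval's identity,
$(m_*-\delta)_+^2\le\|m\|^2+3\gamma_\varphi+\delta$. Let $\ell\to\infty$, so that
$\gamma_\varphi\to0$, and then let $\delta\to0$. This gives $|m|=m_*$ and completes the
proof of Lemma \ref{pure}.

\section{Droplet shape at low temperatures.}

By Lemmas \ref{trial} and \ref{pure} we have $m_0=m_*$ and $I(m_*e_1)=0$, and
$m_*\to1$ as $\beta\to\infty$. For large $\beta$ the number $r=\rho/m_*$ thus stays in a
compact subset of $(0,1)$. Below, $C$ denotes constants depending only on $\rho$ and $d$.
The letter $\varepsilon$ denotes quantities which depend only on $\rho,d,\beta$ and tend to
$0$ as $\beta\to\infty$.

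For a unit vector field $v$, Lemma \ref{pure} and lower semicontinuity give
\begin{equation}\label{pin}
Km_*-\Phi(Kv)=\min_{|u|=1}\Big(\frac{Km_*}2\|u-v\|^2+I(m_*u)\Big)\ \uparrow\ I(m_*v)
\quad\text{as }K\to\infty .
\end{equation}
For a closed curve $v\in H^1(\T;S^2)$ define the excess cost
\[
\mathcal E(v)=\frac{I(m_*v)}{\beta m_*^2}-\frac12\|v'\|^2\ge0 .
\]

We shall use one elementary observation twice. Let $u$ be a unit vector field on a
torus. Let $c_j$ be its Fourier coefficient at the $j$-th unit vector, and let $w$ be the
sum of its modes with $|k|>1$. The function $|u-w|^2-1$ has $L^1$ norm at most $3\|w\|$.
Reading off its Fourier coefficients, we find that
\begin{equation}\label{alg}
\bar u\cdot c_j,\quad c_i\cdot c_j,\quad c_i\cdot\overline{c_j}\ \ (i\ne j),\quad
|\bar u|^2+2\sum_j|c_j|^2-1\quad\text{have modulus at most }3\|w\| .
\end{equation}
In particular, the Gram matrix of $\bar u,\operatorname{Re}c_j,\operatorname{Im}c_j$ is
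$\operatorname{diag}(|\bar u|^2,\frac12|c_j|^2,\frac12|c_j|^2)+O(\|w\|)$.

\begin{lemma}\label{stab}
The function $r'\mapsto\mathcal E(v_{r'})$ is continuous at $r$. There is a number
$\kappa$ with $|\kappa|\le\varepsilon$ such that, for all $v\in H^1(\T;S^2)$,
\begin{equation}\label{st}
\mathcal E(v)\ge\mathcal E(v_r)+\kappa(|\bar v|^2-r^2)-\varepsilon\,\mathcal Q(v),
\end{equation}
where $\mathcal Q(v)=(|\bar v|^2-r^2)^2+\sum_{|k|\ge2}(k^2-1)|\hat v_k|^2$.
\end{lemma}

\begin{proof}
For $\zeta\in H^1(\T;\mathbb C^2)$ put
\[
R^\zeta(t)=T(t)R_r\exp\begin{pmatrix}0&-\zeta_1&-\zeta_2\\ \zeta_1&0&0\\ \zeta_2&0&0\end{pmatrix},
\qquad v^\zeta=R^\zeta e_1 .
\]
Small real $\zeta$ form a chart of $H^1(\T;S^2)$ near $v_r$. For such $\zeta$ put
$f(\zeta)=\mathcal E(v^\zeta)$. By (\ref{up}), $0\le f\le C/\beta$. The first component of
$v_r$ is $r>0$, and $H^1(\T)\subset L^\infty$. So there is $\delta_0=\delta_0(\rho)>0$ such
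that the field $h_x=Kn^{-2}v^\zeta(x_1/n)$ satisfies (\ref{ly}) for all $K>0$ and all complex
$\zeta$ with $\|\zeta\|_{H^1}\le3\delta_0$.

{\em An upper bound.} We claim that, uniformly in $K$,
\begin{equation}\label{cx}
|Z_n(h)|\le e^{C\beta n^{d-2}}Z_n(Kn^{-2}e_1).
\end{equation}
We use a complex rotation, in the spirit of \cite{mcs}. The integral of an entire function
over the sphere is invariant under $SO(3)$, and by analyticity under $SO(3,\mathbb C)$.
Substitute $S_x\to R_xS_x$ with $R_x=R^\zeta(x_1/n)$. The field becomes $Kn^{-2}e_1$. The
interaction on the bond $b=xy$ becomes $\beta S_x\cdot U_bS_y$, where $U_b=R_x^TR_y$ and
$\sum_b|U_b-1|^2\le Cn^{d-2}$.

Since $U_b^TU_b=1$, the symmetric part of $U_b-1$ is $O(|U_b-1|^2)$. Hence
$\operatorname{Re}U_b$ lies within $C|U_b-1|^2$ of a real rotation $O_b$. Thus $|Z_n(h)|$ is at
most $e^{C\beta n^{d-2}}$ times the partition function with interactions
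$\beta S_x\cdot O_bS_y$.

That partition function is largest when all $O_b=1$. This is the diamagnetic inequality,
cf.\ \cite{bfs}. To check it, expand all exponentials. A moment of the uniform measure on the
sphere is a positive multiple of a sum over pairings. Each term is then a positive coefficient
times factors $\operatorname{tr}O$ and $e_1\cdot Oe_1$, where $O$ is a product of the matrices
$O_b^{\pm1}$. These factors have modulus at most $3$ and $1$ respectively. This proves
(\ref{cx}).

{\em Smoothness.} Take real $\zeta,\omega$ with $\|\zeta\|_{H^1}\le\delta_0$ and
$\|\omega\|_{H^1}=1$. Use $\zeta+z\omega$ in the definition of $h$. The function
\[
F(z)=\frac1{\beta n^{d-2}}\ln\frac{Z_n(h)}{Z_n(Kn^{-2}e_1)}
\]
is holomorphic for $|z|<2\delta_0$, and $\operatorname{Re}F\le C$ by (\ref{cx}). For real $z$,
Eq.~(\ref{pin}) shows that its limit in $n$ lies in $[-C,0]$, and that this limit tends to
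$-I(m_*v^{\zeta+z\omega})/\beta$ as $K\to\infty$. The integral $\int v'\cdot v'$, with
$v=v^{\zeta+z\omega}$, is also holomorphic and bounded.

By the theorems of Borel--Carath\'eodory and Vitali, $f(\zeta+z\omega)$ therefore extends to a
holomorphic function on $|z|<\delta_0$, bounded by $C$. On the real diameter it is bounded by
$C/\beta$. By the two-constants theorem and Cauchy's estimates, its first two derivatives at
$z=0$ are at most $\varepsilon$ in modulus, uniformly in $\zeta$ and $\omega$.

So $f+\varepsilon\|\cdot\|_{H^1}^2$ is convex, and it is differentiable along lines. Its
directional derivative at $0$ is then linear, and we obtain
\[
\|df(0)\|\le\varepsilon,\qquad|f(\zeta)-f(0)-df(0)\zeta|\le\varepsilon\|\zeta\|_{H^1}^2 .
\]
This includes the asserted continuity.

{\em Symmetry.} A shift of $\zeta$ in $t$ translates and rotates $v^\zeta$. It therefore
preserves both $f$ and $f_1(\zeta)=|\overline{v^\zeta}|^2$. Hence $df(0)\zeta$ and
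$df_1(0)\zeta$ depend only on the mean of $\zeta$. For constant $\zeta$, the curve $v^\zeta$ is a
spiral $v_{r'}$ rotated about $e_1$. So on constants $f$ is a function of $r'$, and $f_1=r'^2$.
Since $0<r<1$, it follows that $df(0)=\kappa\,df_1(0)$ with $|\kappa|\le\varepsilon$.
Consequently,
\begin{equation}\label{loc}
|f(\zeta)-f(0)-\kappa(f_1(\zeta)-r^2)|\le\varepsilon\|\zeta\|^2_{H^1}.
\end{equation}

{\em Conclusion.} Suppose that $\mathcal Q(v)\le\delta_1$, with $\delta_1=\delta_1(\rho)$ small.
By (\ref{alg}), some $O\in O(3)$ brings $v$ within $C\mathcal Q(v)^{1/2}$ of $v_r$ in $H^1$. Then
$Ov=v^\zeta$ with $\|\zeta\|_{H^1}^2\le C\mathcal Q(v)$, and (\ref{loc}) gives (\ref{st}). If
$\mathcal Q(v)>\delta_1$, then (\ref{st}) follows, with a larger $\varepsilon$, from
$\mathcal E(v)\ge0$, $\mathcal E(v_r)\le C/\beta$ and the bound on $\kappa$.
\end{proof}

We can now show that $\mathcal D\subset\mathcal S$. By Lemmas \ref{low} and \ref{pure}, an
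element of $\mathcal D$ has the form $m_*u$, with $u\in H^1(\T^d;S^2)$ and $|\bar u|\le r$.
Number the axes so that $|c_1|$ is the largest of the $|c_j|$. Put
\[
\Delta=r^2-|\bar u|^2+\sum_{|k|>1}(|k|^2-1)|\hat u_k|^2\ge0,\qquad\text{so that}\qquad
\tfrac12\|\nabla u\|^2=2\pi^2(1-r^2+\Delta).
\]
Apply (\ref{slice}) with $h=Ku$. Writing $u_y=u(\cdot,y)$, we get
\[
I(m_*u)\ge m_*\langle a,\nabla_yu\rangle-\frac{\|a\|^2}{2\beta}
+\int\big(Km_*-\Phi(Ku_y)\big)\,dy .
\]
Optimize over $a$ and let $K\to\infty$. By (\ref{pin}) and monotone convergence,
\[
\frac{I(m_*u)}{\beta m_*^2}\ge\frac12\|\nabla u\|^2+\int\mathcal E(u_y)\,dy .
\]
On the other hand, letting $r'\uparrow r$ shows that $I(m_*u)\le I_\rho\le I(m_*v_r)$. Therefore
\begin{equation}\label{key}
2\pi^2\Delta\le\int\big(\mathcal E(v_r)-\mathcal E(u_y)\big)\,dy .
\end{equation}

In particular $\Delta\le C/\beta$. Since $\|w\|^2\le\Delta$, Eq.~(\ref{alg}) shows that
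$\bar u$, $\operatorname{Re}c_1$ and $\operatorname{Im}c_1$ are nearly orthogonal, with lengths
bounded below. As $N=3$, they form a basis of the spin space. By (\ref{alg}) again, their
products with $c_j$, $j\ge2$, are $O(\Delta^{1/2})$. Hence $|c_j|^2\le C\Delta$ for $j\ge2$, and
\[
W:=\int|\overline{u_y}-\bar u|^2dy\le2\sum_{j\ge2}|c_j|^2+\Delta\le C\Delta .
\]
It follows that
\[
\Big|\int(|\overline{u_y}|^2-r^2)\,dy\Big|\le W+\Delta\le C\Delta,\qquad
\int\mathcal Q(u_y)\,dy\le8W+2\Delta^2+\Delta\le C\Delta .
\]
Inserting (\ref{st}) into (\ref{key}), we arrive at $2\pi^2\Delta\le C\varepsilon\Delta$.

For $\beta\ge\beta_0(\rho,d)$ this forces $\Delta=0$. Then $w=0$, $|\bar u|=r$, and $c_j=0$ for
$j\ge2$. By (\ref{alg}), $u(\xi)=Ov_r(\xi_1)$ for some $O\in O(3)$. Thus
$\mathcal D\subset\mathcal S$.

The set $\mathcal S$ does not depend on the subsequence. So, along the full sequence, the
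complement of any weak neighbourhood of $\mathcal S$ has $P_n^\rho$-probability at most
$e^{-cn^{d-2}}$. Likewise $P_n(|M_n|\le\rho)\ge e^{-C\beta n^{d-2}}$.

It remains to pass to the $L^2$ distance. A preliminary averaging over blocks of a fixed side
$\ell$ changes the averages over blocks of side $\ell_n$ by $O(\ell/\ell_n)$. Choose $\ell$ so
that the corresponding $\gamma_\varphi$ is small, and then choose $L$ large. By (\ref{hi}), the
modes $|k|>L$ of the block averages have a small norm, except on an event of
$P_n^\rho$-probability at most $e^{-n^{d-2}}$. The modes $|k|\le L$ are controlled by the weak
statement, because $\ell_n/n\to0$. This proves item 3.

\section{The mixed phase and quasi-averages.}

Let $\mathcal G$ be the compact group generated by $O(3)$ and the permutations of the axes. It
preserves $P_n^\rho$ and acts transitively on $\mathcal S$. Every limit law of $m_n$ is therefore
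the unique invariant law on $\mathcal S$. This is item 4.

The tilt in item 5 changes probabilities by factors $e^{o(n^{d-2})}$, so $m_n$ still concentrates
near $\mathcal S$. Given the orbit of a configuration, the group element $\Gamma\in\mathcal G$ has
density proportional to $\exp(\epsilon_nn^d\langle f,\Gamma m_n\rangle)$ with respect to Haar
measure. The functions $\Gamma\mapsto\langle f,\Gamma m\rangle$, $m\in X$, are equicontinuous, and
$\epsilon_nn^d\to\infty$. Hence $\langle f,\Gamma m_n\rangle$ is within $o(1)$ of its maximum over
the orbit, in probability. That maximum tends to $\max_{\mathcal S}\langle f,\cdot\rangle$, which
proves item 5.

\section{Discussion.}

The picture found in \cite{pat} survives when the single spherical constraint is replaced by a
constraint at every site. For the Heisenberg model at low temperatures the agreement goes beyond
the qualitative one hoped for there. The profile is a pure cosine, and the macroscopic correlation
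function of the mixed phase has the same form. Fluctuations on all smaller scales only replace
$s$ by $m_*$.

There is also a difference. The spherical gas may share its amplitude among the $d$ axes in any
proportion, which produces rounded squares and ellipses. In the Heisenberg model, the mean and one
rotating pair of components use up the whole spin space. Only the maximally asymmetric shape is
left. The set $\mathcal S$ has $2d$ connected components, labelled by the axis and the chirality.

Several questions remain open. The exact shape is proved only for $N=3$ and
$\beta\ge\beta_0(\rho,d)$, with no uniformity as $\rho\to0$ or $\rho\to m_*$. For $N\ge4$ we have
only the approximation of item 2. We have not treated the singular conditioning on an exact value
of $M_n$. Finally, we have not identified the rate function $I$, although we have found its
constrained minimizers.

\end{document}
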